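\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,amsfonts}
\usepackage{mathrsfs}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\si}{\sigma}
\newcommand{\vps}{\varepsilon}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\Qg}{Q_{\mathrm{gain}}}
\newcommand{\TT}{\mathsf{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
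\newcommand{\cU}{\mathcal{U}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}
\title[Weakly inhomogeneous data in a general bounded domain]{The Boltzmann equation with weakly inhomogeneous data in a general bounded domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the hard-sphere Boltzmann equation with specular reflection in an arbitrary bounded $C^2$ domain of $\R^3$, with no convexity assumption. For data close to a radial homogeneous datum of any size, we construct a unique global solution. It converges exponentially to the Maxwellian, pointwise, with a prefactor that lies in $L^p$ for every $p<\infty$. The convergence is uniform if the boundary has finite order of contact with lines, which covers all analytic domains and an open dense set of smooth domains. This extends a theorem of Guo and Liu for strictly convex analytic domains, and it applies in particular to perturbations of the Maxwellian.
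\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{The problem}
A rarefied gas of hard spheres in a container $\Om\subset\R^3$ with perfectly reflecting walls is described by
\begin{equation}\label{be}
\left\{\begin{aligned}
&\pa_tF+v\cdot\na_xF=Q(F,F),&& t>0,\ x\in\Om,\ v\in\R^3,\\
&F(0,x,v)=F_0(x,v),&& x\in\Om,\ v\in\R^3,\\
&F(t,x,v)=F(t,x,\mathcal R_xv),&& t>0,\ x\in\pa\Om,\ v\in\R^3.
\end{aligned}\right.
\end{equation}
Here $\mathcal R_xv=v-2(v\cdot\bn(x))\bn(x)$, where $\bn$ is the outer unit normal, and
\[
Q(F_1,F_2)=\Qg(F_1,F_2)-F_2RF_1,\qquad RF_1(v)=2\pi\int_{\R^3}|v-v_*|F_1(v_*)\,dv_*,
\]
\[
\Qg(F_1,F_2)(v)=\int_{\R^3\times\Sp}|(v_*-v)\cdot\om|\,F_1(v_*')F_2(v')\,dv_*d\om,
\]
with $v'=v+[(v_*-v)\cdot\om]\om$ and $v_*'=v+v_*-v'$. A solution of the homogeneous equation
\begin{equation}\label{hbe}
\pa_tG=Q(G,G),\qquad G(0,v)=G_0(v),
\end{equation}
satisfies the boundary condition exactly when it is radial. We ask whether these solutions, which may be far from equilibrium, are stable for all time. Without a boundary, this question was answered by Arkeryd, Esposito and Pulvirenti \cite{AEP}. Guo and Liu \cite{GL} answered it for \eqref{be} when $\Om$ is strictly convex and analytic. Our purpose is to remove both restrictions.

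\subsection{Domain and characteristics}
We assume that $\Om=\{\xi<0\}$ is bounded and connected, with $\xi\in C^2(\R^3)$ and $\na\xi\ne0$ on $\{\xi=0\}$.

Let a particle leave $x\in\overline\Om$ with velocity $\om\in\Sp$, and let $X(\si;x,\om)$, $V(\si;x,\om)$ be its position and velocity at arclength $\si$. It moves in a straight line until it has a \emph{contact} with $\pa\Om$. The contact is \emph{transversal} if $V\cdot\na\xi\neq0$, and then an outgoing velocity is reflected. It is \emph{diffractive} if $V\cdot\na\xi=0$ and $\na^2\xi(V,V)<0$, and then the particle goes straight on. Otherwise it is \emph{degenerate}, and the trajectory is stopped. A trajectory \emph{chatters} if it has infinitely many contacts within a finite length.

Equip $D=\Om\times\Sp$ with the measure $dx\,d\om/4\pi$. Almost every trajectory has only transversal contacts and does not chatter, and $\Phi_\si=(X(\si),V(\si))$, $\si\in\R$, is a measure-preserving flow on $D$. This is classical \cite[Chapter 6]{CFS}: the tangent lines form a null set, the billiard map preserves the finite measure $|\om\cdot\bn|\,dS\,d\om$, and by Poincar\'e recurrence the sum of the chord lengths diverges almost everywhere.

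Put $Z_s(x,r\om)=(X(rs;x,\om),rV(rs;x,\om))$ for $r>0$. We write $\TT f=S$, $f(0)=f_0$, if
\begin{equation}\label{mild}
f(t,Z_t(x,v))=f_0(x,v)+\int_0^tS(s,Z_s(x,v))\,ds
\end{equation}
for almost every $(x,v)$ and all $t$. A \emph{solution} of \eqref{be} is a solution of $\TT F=Q(F,F)$, $F(0)=F_0$.

For uniform estimates, and only for those, we use the condition
\begin{equation}\label{nc}
\text{for every }x\in\overline\Om,\text{ the trajectory from }(x,\om)\text{ does not chatter for almost every }\om.
\end{equation}
We say that $\Om$ is of \emph{finite type} if, for some $k\ge3$, we have $\xi\in C^k$ and
\begin{equation}\label{ft}
\sum_{i=1}^k|(\om\cdot\na)^i\xi(x)|>0\qquad\text{for all }x\in\pa\Om,\ \om\in\Sp.
\end{equation}
Finite type implies \eqref{nc}, by Lemma \ref{ftlem}. Every $C^3$ domain with $\na^2\xi>0$ is of finite type. So is every analytic domain: a line with contact of infinite order would lie in the compact set $\pa\Om$, and compactness gives a uniform $k$. Finally, \eqref{ft} with $k=5$ holds for an open dense set of smooth domains. Indeed its failure imposes six equations on five variables, so by Sard's theorem it holds after almost every small perturbation of $\xi$ near $\overline\Om$ by a polynomial of degree five.

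\subsection{Main results}
Let $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$, $\jb v=\sqrt{1+|v|^2}$, $w_l=\jb v^l$ and $\hat v=v/|v|$. Let $\cN$ be the space spanned by $1$, $|v|^2$ and the functions $b(x)\cdot v$, where $b(x)=b_0+\varpi\times x$ is tangent to $\pa\Om$. A nonzero $b$ exists only if $\Om$ has an axis of symmetry. As in \cite{GL}, we normalize mass, energy and angular momentum:
\begin{equation}\label{con}
\int_{\R^3}G_0\,(1,|v|^2)\,dv=(1,3),\qquad \int_{\Om\times\R^3}(F_0-G_0)\varphi\,dxdv=0\quad\text{for all }\varphi\in\cN.
\end{equation}
Write $L^{\infty-}=\bigcap_{p<\infty}L^p(D)$. Given $l>6$, we call $F$ \emph{admissible} if for each $T<\infty$ there is $\Psi_T\in L^{\infty-}$ with $w_l|F(t,x,v)|\le\Psi_T(x,\hat v)$ almost everywhere on $t\le T$. This holds in particular if $w_lF$ is bounded.

\begin{theorem}\label{mth}
Let $\Om$ be any bounded connected $C^2$ domain and let $l>6$. Let $G_0\ge0$ be radial with $\|w_lG_0\|_\infty<\infty$. There are positive constants $\vps_0,\la,C$ and $C_p$ $(1\le p<\infty)$ such that the following holds whenever $F_0\ge0$, \eqref{con} is satisfied and
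\[
\vps:=\|w_l[F_0-G_0]\|_\infty\le\vps_0 .
\]
\begin{enumerate}
\item[(i)] Problem \eqref{be} has a unique global admissible solution $F\ge0$. There is a function $\Psi$ on $D$, with $\|\Psi\|_{L^p(D)}\le C_p\vps$ for every $p<\infty$, such that almost everywhere
\begin{equation}\label{main}
w_l|F(t,x,v)-G(t,v)|\le e^{-\la t}\Psi(x,\hat v),\qquad w_l|G(t,v)-\mu(v)|\le Ce^{-\la t}.
\end{equation}
\item[(ii)] If $\Om$ is of finite type, or more generally if \eqref{nc} holds, then $\Psi\le C\vps$. Hence for $t\ge0$
\[
\|w_l[F(t)-G(t)]\|_\infty\le C\vps e^{-\la t},\qquad\|w_l[F(t)-\mu]\|_\infty\le Ce^{-\la t}.
\]
\end{enumerate}
\end{theorem}

Thus existence, uniqueness and exponential convergence require no geometric hypothesis. We do not know whether \eqref{nc} can be dropped from (ii). Individual chattering trajectories do occur, even in smooth domains \cite{Hal,Tay}. We do not discuss the continuity of $F$.

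We now compare the theorem with earlier work. Near $\mu$, Guo \cite{Guo} solved \eqref{be} in strictly convex analytic domains by his $L^2$--$L^\infty$ method, and polynomial weights were treated in such domains in \cite{Bri,GL}. Kim and Lee \cite{KL1} replaced analyticity by $C^3$ regularity. In these convex domains, Duan, Ko and Lee \cite{DKL} allowed data of large amplitude and small relative entropy, a class of data that we do not consider. The non-convex results known to us concern perturbations of $\mu$, with Gaussian weights, in two symmetric geometries: periodic cylinders with analytic cross-section \cite{KL2}, and solid tori obtained by revolving an analytic convex curve \cite{KKL}. The general non-convex problem is described as open in \cite{KKL}. The case $G_0=\mu$ of Theorem \ref{mth} addresses that problem in polynomially weighted norms.

The linear $L^2$ theory does not need convexity \cite{Guo,BCMT,CK}. The obstacle is the passage to a norm that controls $Q$. Following an idea of Vidav \cite{Vid}, the papers above make a change of variables along the billiard flow, uniformly in the starting point. This is where grazing and the number of reflections have to be controlled.

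Our proof has three steps. First, we show that in every $C^2$ domain an average over directions, placed between two averages along the flow, maps $L^p$ to $L^{9p/4}$. The proof does not differentiate the flow or count reflections. A quadratic nonlinearity only halves the exponent, so the inequality $9/4>2$ makes an $L^\infty$ bound unnecessary. Second, we prove linear decay around $G$ in a norm with the supremum over time and speed taken inside the $L^p(D)$ norm. This norm fits the first step, because particles of all speeds follow the same paths. Third, we bound the collision frequency $RF$ from below and close the nonlinear estimate. For (ii) we add a compactness argument based on the symplectic structure of a pencil of rays.

Section \ref{pre} contains estimates for the collision operator. The three steps are carried out in Sections \ref{bil}, \ref{lin} and \ref{non}, and Theorem \ref{mth} is proved in Section \ref{proof}.

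{\it Notations:} The norm $\|\cdot\|_p$ is taken over $\Om$, $D$ or $\Om\times\R^3$, according to the variables of the function, and $|\cdot|_p$ is taken in $v$ or $\om$ alone. Functions on $\Om$ are regarded as functions on $D$, and functions on $D$ are evaluated at $(x,\hat v)$. We set $\chi_N=\mathbf 1_{|v|\le N}$ and $\chi_N^c=1-\chi_N$. Constants may depend on $\Om$, $l$ and $G_0$, but not on the time interval unless this is indicated.

\section{Preliminary}\label{pre}
We use the following facts about \eqref{hbe}. The uniform bound is due to Carleman \cite{Car}; see also \cite{Ark83} and \cite[Proposition 2.1]{GL}. For the rate, see Arkeryd \cite{Ark88} and Mouhot \cite{Mou}.

\begin{proposition}\label{Gex}
Let $G_0\ge0$ be radial and normalized as in \eqref{con}, with $|w_lG_0|_\infty<\infty$ for some $l>6$. Then \eqref{hbe} has a global radial solution $G\ge0$ that conserves mass and energy, and for some $C,c>0$
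\[
\sup_{t\ge0}|w_lG(t)|_\infty<\infty,\qquad |G(t)-\mu|_1\le Ce^{-ct}.
\]
\end{proposition}

Fix $M_0$ with $G(t),\mu\le M_0w_{-l}$ for all $t$. Let $\mathscr C$ be the set of radial functions $H$ with $0\le H\le M_0w_{-l}$ and $\int H=1$. The integral of $w_{-l}$ over the ball $|v_*-v|\le\de\jb v$ is $O(\de^3)$, uniformly in $v$. Hence, for any $H$, radial or not,
\begin{equation}\label{lb}
0\le H\le M_0w_{-l}\ \text{ and }\int H\,dv\ge c>0\quad\Longrightarrow\quad RH\ge\nu\jb v,\quad\nu=\nu(c,M_0,l)>0.
\end{equation}
For $H\in\mathscr C$ we thus have $RH\ge\nu_0\jb v$ with a fixed $\nu_0>0$. Also $RH\ge2\pi|v|$ by Jensen's inequality. We set
\[
K_Hf=2\Qg(H,f)-HRf,\qquad K^+_Hf=2\Qg(H,f)+HRf .
\]

Carleman's representation
\[
\Qg(F_1,F_2)(v)=2\int_{\R^3}\frac{F_2(v+\zeta)}{|\zeta|}\int_{\zeta^\perp}F_1(v+\eta)\,d\eta\,d\zeta
\]
is symmetric in $F_1,F_2$, so $Q(H,f)+Q(f,H)=K_Hf-fRH$. For any radial $H$ it reads $\Qg(H,f)=\int\mathbf k_H(v,v')f(v')\,dv'$, where
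\begin{equation}\label{ker}
\mathbf k_H(v,v')=\frac{4\pi}{\varrho}\int_{|d|}^\infty H(s)s\,ds,\qquad\varrho=|v'-v|,\quad d=\frac{v\cdot(v'-v)}{\varrho}.
\end{equation}
We shall use the singular weight $m(v)=|v|^{-1}w_{1-l}\ge w_{-l}$.

\begin{lemma}\label{bilin}
For functions $\phi_1,\phi_2\ge0$ on $\Sp$,
\[
\Qg(m\phi_1,m\phi_2)\le Cw_{1-l}|\phi_1|_6|\phi_2|_6,\qquad R(m\phi_1)\le C\jb v|\phi_1|_6.
\]
\end{lemma}
\begin{proof}
The second bound is immediate. By the Cauchy--Schwarz inequality and symmetry, the square of $\Qg(m\phi_1,m\phi_2)$ is at most $\Qg(m,m\phi_1^2)\Qg(m,m\phi_2^2)$. So it is enough to show $\Qg(m,m\phi)\le Cw_{1-l}|\phi|_3$. Put $r=|v|$ and $r'=|v'|$, and let $\vartheta$ be the angle between $v$ and $v'$. We have $\mathbf k_m\le C\jb d^{2-l}/\varrho$ and $1/\sin\vartheta\in L^{3/2}(\Sp)$. It therefore suffices to prove, for fixed $\vartheta$, that
\begin{equation}\label{ang}
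\int_0^\infty\jb d^{2-l}\jb{r'}^{1-l}\frac{r'}{\varrho}\,dr'\le\frac{C\jb r^{1-l}}{\sin\vartheta}.
\end{equation}
For $r\le2$ this follows from $\varrho\ge r'\sin\vartheta$. For $r\ge2$ we consider three regions.

If $r'\le r/2$, then $|d|\ge r/3$ and $\varrho\ge r/2$, and the contribution is at most $Cr^{1-l}$. The region $r'\ge r/2$, $|d|\ge r/2$ contributes at most $Cr^{4-2l}/\sin\vartheta$. Finally let $r'\ge r/2$ and $|d|\le r/2$. The component of $v'-v$ orthogonal to $v$ has length $r'\sin\vartheta=\varrho\sqrt{1-d^2/r^2}$, so
\[
\frac{\pa d}{\pa r'}=\frac{r^2r'\sin^2\vartheta}{\varrho^3}\ge\frac{3r^2}{4r'\varrho}.
\]
The integrand is then at most $Cr^{1-l}\jb d^{2-l}\pa_{r'}d$. As $d$ is increasing in $r'$ on all of $(0,\infty)$, this region contributes at most $Cr^{1-l}$.
\end{proof}

The next lemma is a form of the classical smallness of $K_H$ at large velocities; compare \cite{Car,AEP,GMM}.

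\begin{lemma}\label{tail}
There are $\theta\in(0,1)$ and $N\ge1$ such that, for all $H\in\mathscr C$,
\begin{gather}
K_H^+(\chi_N^cw_{-l})\le\theta\,w_{-l}RH,\label{t1}\\
K_H^+(\chi_N|f|)\le Cw_{1-l}|\chi_Nf|_2,\qquad\chi_NK_H^+|f|\le C|w_3f|_2.\label{t2}
\end{gather}
\end{lemma}
\begin{proof}
For fixed $r,r'$ we have $d\hat v'=2\pi\varrho\,d\varrho/(rr')$ on $|r-r'|\le\varrho\le r+r'$, and $d=(r'^2-r^2-\varrho^2)/(2\varrho)$. The inequality $|d|\le s$ holds if and only if $r_*^2:=s^2+r'^2-r^2\ge0$ and $|s-r_*|\le\varrho\le s+r_*$. Thus \eqref{ker} gives
\[
2\Qg(H,\chi_N^cw_{-l})\le\frac{32\pi^2}{r}\iint_{r'>N,\ s^2+r'^2\ge r^2}\min(r,r',s)H(s)s\,(r')^{1-l}\,ds\,dr'.
\]
For $r\le\sqrt N$ this is at most $CN^{2-l}\le CN^{2-l/2}w_{-l}$. For $r\ge\sqrt N$ and $0<\eta<1$, bound the minimum by $s$ when $s\le\eta r$ and by $r'$ otherwise. Since $4\pi\int Hs^2ds=1$, we obtain the bound
\[
\Big\{\frac4{l-2}(1-\eta^2)^{1-l/2}+C_\eta N^{3-l}\Big\}\,2\pi r^{1-l}.
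\]
In addition $HR(\chi_N^cw_{-l})\le CN^{4-l}w_{1-l}$. Now $4/(l-2)<1$ and $RH\ge\max(2\pi r,\nu_0\jb r)$, so \eqref{t1} follows by taking $\eta$ small and then $N$ large.

For \eqref{t2}, use $\mathbf k_H\le C\jb d^{2-l}/\varrho$ and the Cauchy--Schwarz inequality. Note that $1/\varrho$ is locally square integrable, that $w_{-2}\in L^2$, and that $\mathbf k_H\le Cw_{1-l}(v)$ when $r'\le N$ and $r\ge2N$.
\end{proof}

Finally, for $h$ on $D$ let $\cM h=\sup_{L>0}L^{-1}\int_0^L|h|\circ\Phi_{-\si}\,d\si$. Wiener's maximal ergodic theorem \cite{Wie} states that $\|\cM h\|_p\le C_p\|h\|_p$ for $1<p\le\infty$. For $c,r>0$ we have
\begin{equation}\label{max}
\int_0^\infty e^{-c\jb rs}\jb r\,|h|\circ\Phi_{-rs}\,ds\le c^{-1}\cM h .
\end{equation}

\section{Averages along the billiard flow}\label{bil}
For $h$ on $D$ and a fixed $c_0>0$, define
\[
\Pi h(x)=\frac1{4\pi}\int_{\Sp}h(x,\om)\,d\om,\qquad\cA h=\frac12\int_{-1}^1h\circ\Phi_\si\,d\si,\qquad\cE h=\int_\R e^{-c_0|\si|}h\circ\Phi_\si\,d\si .
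\]
These operators are bounded on every $L^p(D)$ and self-adjoint on $L^2(D)$. The two results of this section are the following.

\begin{proposition}\label{gain}
In every bounded $C^2$ domain, $\|\cA\Pi\cA h\|_{9p/4}\le C_p\|h\|_p$ for $4\le p<\infty$.
\end{proposition}

\begin{proposition}\label{unif}
Assume \eqref{nc} and let $\cG=\Pi\cE$. For every $\eta>0$ there is $C_\eta$ such that
\[
\|\cG^2g\|_\infty\le\eta\|g\|_\infty+C_\eta\|g\|_1\qquad\text{for all }g\in L^\infty(\Om).
\]
\end{proposition}

\subsection{Gain of integrability}
Only two geometric facts are needed.

\begin{lemma}\label{geo}
\emph{(a)} On a piece of trajectory of length at most $2$, the total variation of $V$ is at most $C$, and the length spent in any ball of radius $r$ is at most $Cr$.

\emph{(b)} For every $x\in\Om$ and $0<\de\le1$, the set of $\om$ for which both segments $[x,x+\de\om]$ and $[x,x-\de\om]$ meet $\pa\Om$ has measure at most $C\de$.
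\end{lemma}
\begin{proof}
(a) The function $V\cdot\na\xi(X)$ is bounded and has bounded derivative between contacts. At a contact it jumps by $-|\na\xi||\Delta V|$, where $\Delta V$ is the jump of $V$. This bounds $\sum|\Delta V|$. Given a ball $B(y,r)$, let $\zeta(x)$ have components $\max(-r,\min(r,x_i-y_i))$. Then $\mathbf 1_{B(y,r)}(X)\le V\cdot\frac d{d\si}\zeta(X)$ and $|\zeta|\le\sqrt3r$. An integration by parts gives the second claim.

(b) By Rolle's theorem, $\om\cdot\na\xi$ vanishes within distance $\de$ of $x$, so $|\om\cdot\na\xi(x)|\le C\de$. For small $\de$ the point $x$ is close to $\pa\Om$, so $|\na\xi(x)|$ is bounded below.
\end{proof}

\begin{proof}[The proof of Proposition \ref{gain}]
For a measurable set $\cT\subset D$ put $\rho_\cT=\Pi\cA\mathbf 1_\cT$. Then $0\le\rho_\cT\le1$ and $\int_\Om\rho_\cT=|\cT|$. By self-adjointness and Lemma \ref{geo}(a),
\begin{equation}\label{fro}
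\int_{\Om\cap B(y,r)}\rho_\cT\,dx=\int_\cT\cA\mathbf 1_{B(y,r)}\le Cr|\cT|.
\end{equation}

\emph{Step 1.} Let $g\ge0$ be bounded on $\Om$ and extended by zero, and put $Ig=|x|^{-2}*g$. We claim that there is $C_1\ge1$ such that, for $0<\de\le1$,
\begin{equation}\label{tt}
\int_\Om\rho_\cT g\,dx\le C_1\de\|g\|_1+C\big(\de^{-1}|\cT|\,\|g\|_1\|Ig\|_\infty\big)^{1/2}.
\end{equation}
The left side equals $\int_Dg\cA\mathbf 1_\cT$. Let $D_\pm$ be the set of $(x,\om)$ with $[x,x\pm\de\om]\subset\Om$. By Lemma \ref{geo}(b), the complement of $D_+\cup D_-$ contributes at most $C_1\de\|g\|_1$.

Put $h_1=\int_{-2}^2\mathbf 1_\cT\circ\Phi_\si\,d\si$, so that $\|h_1\|_2\le4|\cT|^{1/2}$. On $D_+$ we have $\cA\mathbf 1_\cT(x,\om)\le h_1(x+\si\om,\om)$ for $0\le\si\le\de$. Averaging in $\si$ gives
\[
\int_{D_+}g\cA\mathbf 1_\cT\le\int_Dh_1g_\de,\qquad g_\de(y,\om)=\frac1\de\int_0^\de g(y-\si\om)\,d\si.
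\]
As in the usual $L^2$ estimate for the X-ray transform, polar coordinates give
\[
\|g_\de\|_2^2\le\frac C\de\int_{\R^3}g(y)\int_{\Sp}\int_0^\infty g(y+\si\om)\,d\si d\om\,dy=\frac C\de\int g\,Ig .
\]
The set $D_-$ is treated in the same way, and \eqref{tt} follows.

\emph{Step 2.} We show that for all $\cU\subset D$ and $\beta>0$
\begin{equation}\label{dense}
J:=\int_{E}\rho_\cU\,dx\le C\beta^{-7/2}|\cU|^{3/2},\qquad E=\{\rho_\cU>\beta\}.
\end{equation}
We may assume $\beta<1$. Apply \eqref{tt} to $\cU$, with $g=\mathbf 1_E$ and $\de=\beta/(2C_1)$. Since $\|I\mathbf 1_E\|_\infty\le C|E|^{1/3}$ and $|E|\le J/\beta$, we get $J\le J/2+C\beta^{-7/6}|\cU|^{1/2}J^{2/3}$. This is \eqref{dense}.

\emph{Step 3.} Fix $\cT$ and $0<\alpha<1$, and suppose that $\cU=\{\cA\rho_\cT>\alpha\}$ has positive measure. By self-adjointness, $\alpha|\cU|\le\int\rho_\cT\rho_\cU$. Take
\[
\beta=C_2\alpha^{-2/7}|\cU|^{1/7},
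\]
with the constant $C_2$ so large that \eqref{dense} gives $J\le\alpha|\cU|/4$. The function $g=\rho_\cU\mathbf 1_{\Om\setminus E}$ then satisfies $\int\rho_\cT g\ge\frac34\alpha|\cU|$ and $\|g\|_1\le|\cU|$. Use $g\le\beta$ on a ball of radius $r$, and \eqref{fro} for $\cU$ on the dyadic shells outside it. This gives
\[
\|Ig\|_\infty\le C\inf_{r>0}\big(\beta r+|\cU|/r\big)\le C(\beta|\cU|)^{1/2}.
\]
Now \eqref{tt} with $\de=\alpha/(4C_1)$ yields $\alpha|\cU|\le C\alpha^{-1/2}|\cT|^{1/2}|\cU|^{3/4}\beta^{1/4}$, that is, $|\cU|\le C\alpha^{-6}\beta|\cT|^2$. Inserting the value of $\beta$, we find
\begin{equation}\label{rwt}
|\{\cA\Pi\cA\mathbf 1_\cT>\alpha\}|\le C\alpha^{-22/3}|\cT|^{7/3}.
\end{equation}

\emph{Step 4.} Since $\cA\Pi\cA\mathbf 1_\cT\le1$ and $9p/4>22/3$, \eqref{rwt} implies $\|\cA\Pi\cA\mathbf 1_\cT\|_{9p/4}\le C_p|\cT|^{28/(27p)}$. If $\|h\|_p=1$, write $|h|=\int_0^\infty\mathbf 1_{\{|h|>a\}}da$. Then
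\[
\|\cA\Pi\cA h\|_{9p/4}\le C_p\int_0^\infty\min(|D|,a^{-p})^{28/(27p)}\,da<\infty.\qedhere
\]
\end{proof}

\subsection{Uniform estimates}
This subsection is used only for part (ii) of the theorem. For smooth boundaries, the first lemma is known from the theory of generalized bicharacteristics \cite{MS}. We give a direct proof in finite regularity.

\begin{lemma}\label{ftlem}
In a domain of finite type, no trajectory chatters.
\end{lemma}
\begin{proof}
Suppose that contacts accumulate. By Lemma \ref{geo}(a), $V$ has a limit there. After reversing the motion, we have a trajectory $X(\tau)$, $\tau>0$, with contacts accumulating at $\tau=0$ and $(X,V)\to(y,e)$ as $\tau\to0$.

Put $z=-\xi(X)\ge0$ and $a=\na^2\xi(X)(V,V)$, and let $W(\tau)$ be the variation of $V$ on $(0,\tau]$. Between contacts $z''=-a$. At a contact $|z'|$ is continuous and $z'$ jumps by $|\na\xi||\Delta V|$. Rolle's theorem gives $z'(0+)=0$, so $e$ is tangent, and
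\begin{equation}\label{zW}
|z'(\tau)|+W(\tau)\le C\int_0^\tau|a|.
\end{equation}
By \eqref{ft}, $a_0(\tau):=\na^2\xi(y+\tau e)(e,e)=c\tau^j(1+o(1))$ with $c\ne0$ and $0\le j\le k-2$. Since $|a-a_0|\le CW$, Gronwall's lemma and \eqref{zW} give
\[
|z'|+W=O(\tau^{j+1}),\qquad a=c\tau^j(1+o(1)).
\]
The function $z$ vanishes at consecutive contacts and is positive between them, so $c>0$.

Between contacts $a'=\na^3\xi(X)(V,V,V)$, and we claim that $\tau a'/a\to j$. For $j=0,1$ this follows from the continuity of $\na^3\xi$. For $j\ge2$ we have $k\ge4$, so $a'=a_0'+O(W)=jc\tau^{j-1}(1+o(1))$.

The energy $E=\frac12(z')^2+az$ is continuous across contacts and positive between them. For small $\tau$ it satisfies $E'=a'z\le(j+1)E/\tau$. Thus $E/\tau^{j+1}$ is nonincreasing, and so it stays above a positive constant as $\tau\to0$. But $E=O(\tau^{2j+2})$ at the contacts, a contradiction.
\end{proof}

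Even in an analytic domain, a set of rays of positive measure from one point may graze the boundary after a reflection; compare the sticky grazing of \cite{KL2}. The next lemma shows that almost all such contacts are diffractive. Identity \eqref{lag} in its proof is the classical Malus--Dupin property of reflected rays.

\begin{lemma}\label{pencil}
Let $\Om$ be $C^2$ and fix $x\in\overline\Om$.

\emph{(a)} The set of $\om$ whose trajectory is stopped by a degenerate contact is null.

\emph{(b)} The preimage of a null set under $(\si,\om)\mapsto X(\si;x,\om)$, $\si>0$, is null.

\emph{(c)} On a straight piece of trajectory preceded only by transversal contacts, the Jacobian of this map vanishes for at most two values of $\si$.
\end{lemma}
\begin{proof}
Start with the lines $x+\si\om$. Reflect them finitely many times at transversal intersections with $\pa\Om$, ignoring all other intersections. By the implicit function theorem this produces, locally in $\om$, a $C^1$ family of lines
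\[
\mathbf x(\si,\om)=\mathbf x(0,\om)+\si e(\om),\qquad|e|=1,
\]
which we call a \emph{branch}. For each $j$, the tuples $(\om,\tau_1,\dots,\tau_j)$ of directions and reflection parameters form locally a graph over $\om$. Hence countably many branches contain all straight pieces of all trajectories from $x$.

For $\alpha\in T_\om\Sp$ put $J_\alpha=\pa_\alpha\mathbf x$ and $J'_\alpha=\pa_\alpha e$. We claim that on every branch
\begin{equation}\label{lag}
J_\alpha,J'_\alpha\perp e,\qquad\alpha\mapsto(J_\alpha,J_\alpha')\text{ is injective},\qquad J_\beta\cdot J'_\alpha=J_\alpha\cdot J'_\beta.
\end{equation}
These properties hold for the initial lines and do not depend on $\si$. Consider a reflection at $y=\mathbf x^\pm(\tau(\om),\om)$, where the signs refer to the lines after and before it. The vector $y_\alpha=\pa_\alpha y=J_\alpha^\pm+e^\pm\pa_\alpha\tau$ is tangent to $\pa\Om$, so $J^+_\alpha=\mathcal R_yJ^-_\alpha$. With the symmetric shape operator $\mathsf S=d\bn$,
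\[
J'^+_\alpha=\mathcal R_yJ'^-_\alpha-2(e^-\cdot\mathsf Sy_\alpha)\bn-2(e^-\cdot\bn)\mathsf Sy_\alpha .
\]
Taking the product with $J^+_\beta=y_\beta-e^+\pa_\beta\tau$ gives
\[
J^+_\beta\cdot J'^+_\alpha=J^-_\beta\cdot J'^-_\alpha-2(e^-\cdot\bn)\,\mathsf Sy_\alpha\cdot y_\beta,
\]
which is symmetric in $\alpha,\beta$. If $J_\alpha^+=0$, then $J^-_\alpha=0$ and $y_\alpha=0$ by transversality, so $J'^+_\alpha=\mathcal R_yJ'^-_\alpha$. This proves \eqref{lag} by induction.

Let $A,B$ be the $2\times2$ matrices of $\alpha\mapsto J_\alpha|_{\si=0}$ and $\alpha\mapsto J'_\alpha$ in orthonormal bases. Up to sign, the Jacobian of $\mathbf x$ is $\det(A+\si B)$. By \eqref{lag}, $A^TB$ is symmetric and
\[
|\det(A+iB)|^2=\det(A^TA+B^TB)>0 .
\]
So the Jacobian is a nonzero polynomial in $\si$ of degree at most two. This proves (c), and (b) follows from the inverse function theorem on each branch.

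For (a), we discard the null set of directions tangent at $x$ if $x\in\pa\Om$. On a branch put $h=\xi\circ\mathbf x$; both $h$ and $\pa_\si h$ are $C^1$. At a degenerate contact $h=\pa_\si h=\pa_\si^2h=0$, because the particle arrives from $\Om$. Suppose that $\pa_\om h$ and $\pa_\om\pa_\si h$ also vanish there, that is,
\[
\na\xi\cdot J_\alpha=0,\qquad\na\xi\cdot J'_\alpha+\na^2\xi(e,J_\alpha)=0\qquad\text{for all }\alpha .
\]
With $b=\bn\times e$, this gives $J_\alpha=p_\alpha b$ and $J'_\alpha=p'_\alpha b+cp_\alpha\bn$, where $c$ is independent of $\alpha$. By \eqref{lag}, the linear map $\alpha\mapsto(p_\alpha,p'_\alpha)$ between planes is injective and has determinant zero, which is impossible.

Hence one of the sets $\{h=0\}$, $\{\pa_\si h=0\}$ is a $C^1$ surface near this $(\si,\om)$, and $\pa_\si$ is tangent to it there. So $\om$ is a critical value of the projection to $\Sp$ of the regular part of that set. Sard's theorem for $C^1$ maps between surfaces gives (a).
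\end{proof}

\begin{proof}[The proof of Proposition \ref{unif}]
By \eqref{nc} and Lemma \ref{pencil}(a), from every $x\in\overline\Om$ almost every trajectory is defined for all $\si\ge0$. By reversibility,
\[
\cG g(x)=\frac1{2\pi}\int_{\Sp}\int_0^\infty e^{-c_0\si}g(X(\si;x,\om))\,d\si d\om
\]
for bounded Borel $g$ and every $x\in\Om$. It suffices to show that $\cG^2g_n(x_n)\to0$ whenever $0\le g_n\le1$, $\|g_n\|_1\to0$ and $\Om\ni x_n\to x\in\overline\Om$.

Let $\Om_0$ be the set of $y\in\Om$ from which almost every trajectory has only transversal contacts. It has full measure by Fubini's theorem. We first show that
\begin{equation}\label{one}
y_n\to y\in\Om_0\quad\Longrightarrow\quad\cG g_n(y_n)\to0.
\end{equation}
By Lemma \ref{pencil}(c), for almost every $(\si_0,\om_0)$ the map $(y',\si,\om)\mapsto(y',X(\si;y',\om))$ is a $C^1$ diffeomorphism near $(y,\si_0,\om_0)$. So $(\si_0,\om_0)$ has a neighborhood $O$ with $\int_Og_n(X(\si;y_n,\om))\,d\si d\om\le C_O\|g_n\|_1$ for large $n$. Finitely many such neighborhoods carry all but an arbitrarily small part of the finite measure $e^{-c_0\si}d\si d\om$. This proves \eqref{one}.

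Next, for almost every $\om$ we have $X(\si;x_n,\om)\to X(\si;x,\om)$ for all $\si>0$. To see this, follow the contacts of the limiting trajectory, which are finite in number on bounded intervals. At a transversal contact, use the implicit function theorem. Near a diffractive contact, $\xi$ is strictly concave along all nearby segments with nearby directions. So the perturbed trajectory has at most one contact there, and the jump of its velocity tends to zero.

By Lemma \ref{pencil}(b), $X(\si;x,\om)\in\Om_0$ for almost every $(\si,\om)$. Hence \eqref{one} gives $\cG g_n(X(\si;x_n,\om))\to0$ for almost every $(\si,\om)$, and dominated convergence completes the proof.
\end{proof}

\section{Exponential decay for the linearized equation}\label{lin}
In this section $\Om$ is any bounded connected $C^2$ domain. We study
\begin{equation}\label{le}
\TT f+fRH=K_Hf+S,\qquad f(0)=f_0,\qquad H(t)\in\mathscr C,
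\end{equation}
on a finite interval $[0,T]$. Put $[f](r)=\|f(\cdot,r\,\cdot)\|_{L^2(D)}$ and
\[
\|f\|_Y=\esssup_{r>0}\jb r^l[f](r),\qquad\tn f_\la=\sup_{0\le t\le T}e^{\la t}\|f(t)\|_Y.
\]
For source terms, the supremum in $t$ is an essential one. Let $\{\varphi_i\}$ be an orthonormal basis of $\cN$ in $L^2(\mu\,dxdv)$, and set $Pf=\sum_i\big(\int f\varphi_i\,dxdv\big)\varphi_i\mu$. This is an orthogonal projection in $\cH=L^2(\mu^{-1}dxdv)$. The elements of $\cN$ are collision invariants and are constant along $Z_s$. Since $l>6$, it follows that
\begin{equation}\label{Pf}
\|Pf\|_\cH\le C\|w_{-1}f\|_Y,\qquad Pf(t)=Pf_0+\int_0^tPS(s)\,ds\quad\text{for solutions of \eqref{le}}.
\end{equation}

Our first goal is the following.

\begin{proposition}\label{Ydec}
There is $\la_2>0$ such that $|w_l[G(t)-\mu]|_\infty\le Ce^{-\la_2t}$. Moreover, for $0\le\la\le\la_2$, every solution of \eqref{le} with $H=G$ and $\tn f_0<\infty$ satisfies
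\begin{equation}\label{Yest}
\tn f_\la\le C\Big\{\|f_0\|_Y+\tn{w_{-1}S}_\la+\sup_{t\le T}e^{\la t}\|Pf(t)\|_\cH\Big\}.
\end{equation}
\end{proposition}

We begin with the decay in $\cH$. It is due to Guo \cite{Guo}; see also \cite{BCMT,CK}. We include his compactness argument to show that $C^2$ regularity is enough.

Let $\nu=R\mu$ and $Lh=\nu h-\mu^{-1/2}K_\mu(\sqrt\mu h)$. Let $\mathbf P$ be the orthogonal projection of $L^2_v$ onto $\mathrm{span}\{1,v,|v|^2\}\sqrt\mu$. We use the following standard facts \cite[Chapter 7]{CIP}. The operator $\nu-L$ is bounded from $L^2_v$ to $L^2_v\cap L^\infty_v$. The operator $L$ is symmetric, $L\mathbf P=0$, and $\int hLh\,dv\ge c|\sqrt\nu(I-\mathbf P)h|_2^2$. In particular, \eqref{le} with $H=\mu$ and $S=0$ defines a contraction semigroup $U(t)$ on $\cH$, with $PU(t)=U(t)P=P$.

\begin{lemma}\label{L2}
There is $\la_0>0$ such that $\|U(t)(I-P)\|_{\cH\to\cH}\le Ce^{-\la_0t}$.
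\end{lemma}
\begin{proof}
It suffices to show $\|U(1)(I-P)\|<1$. If this fails, there are solutions of $\TT h_n+Lh_n=0$ with $P(\sqrt\mu h_n)=0$ and $\|h_n(t)\|_2\to1$ uniformly on $[0,1]$. By the energy identity, $\sqrt\nu(I-\mathbf P)h_n$ and $\nu^{-1/2}Lh_n$ tend to zero in $L^2_{t,x,v}$. Along a subsequence, $h_n$ converges weakly to $h=(a+b\cdot v+c|v|^2)\sqrt\mu$, with $\TT h=0$ and $P(\sqrt\mu h)=0$. Thus
\[
\na c=0,\quad\pa_ib_j+\pa_jb_i=-2\de_{ij}\pa_tc,\quad\pa_tb=-\na a,\quad\pa_ta=0.
\]
It follows that $b=-c'(t)x+b_0(t)+\varpi(t)\times x$ and $\pa_t^2b=0$, so $a,b,c$ are polynomials. Since $h$ does not jump at reflections, $b\cdot\bn=0$ on $\pa\Om$. The divergence theorem gives first $c'=0$, and then $\int_\Om|\pa_tb|^2=-\int_\Om\pa_tb\cdot\na a=0$. Hence $h/\sqrt\mu\in\cN$, and $h=0$.

The averaging lemma \cite{GLPS} states that if $h_n$ and $(\pa_t+v\cdot\na_x)h_n$ are bounded in $L^2_{\rm loc}$, then $\int h_n\varphi(v)\,dv$ is precompact in $L^2_{\rm loc}$ for $\varphi\in C_c^\infty$. Therefore $\mathbf Ph_n$, and hence $h_n$, tends to zero in $L^2_{\rm loc}((0,1)\times\Om;L^2_v)$.

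Each $y\in\pa\Om$ has a neighborhood $O$, a ball $W$ around $-\bn(y)$ and constants $c_1>0$, $s_0\in(0,\frac14)$ such that $\xi(x+sv)\le\xi(x)-c_1s$ for $x\in O$, $v\in W$ and $0\le s\le s_0$. For $x\in O\cap\Om$ and $v\in W$,
\[
h_n(t,x,v)=h_n(t+s_0,x+s_0v,v)+\int_0^{s_0}Lh_n(t+s,x+sv,v)\,ds.
\]
So $h_n\to0$ in $L^2((\frac14,\frac12)\times(O\cap\Om)\times W)$. The norms of $L^2(W)$ and $L^2(\R^3)$ are equivalent on the range of $\mathbf P$, so the same holds with $\R^3$ in place of $W$. A finite covering of $\pa\Om$ gives $\int_{1/4}^{1/2}\|h_n\|_2^2\,dt\to0$, a contradiction.
\end{proof}

Let $\la_1=(1-\theta)\nu_0/2$. For $0\le\la\le\la_1$ we have $RH-\la\ge\frac{1+\theta}2RH$, and hence
\begin{equation}\label{th1}
\theta\int_0^te^{\la(t-s)-\int_s^tRH}RH(s)\,ds\le\theta_1:=\frac{2\theta}{1+\theta}<1.
\end{equation}

\begin{proof}[The proof of Proposition \ref{Ydec}]
\emph{Step 1.} The kernel of $K^+_H$ is nonnegative and depends only on $|v|$, $|v'|$ and $\hat v\cdot\hat v'$. Schur's test on $\Sp$ and Minkowski's inequality give $[K_Hf]\le K_H^+[f]$. Transport preserves $[\,\cdot\,]$ and $RH$ is radial, so
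\[
[f(t)]\le e^{-\int_0^tRH}[f_0]+\int_0^te^{-\int_s^tRH}\big\{K_H^+[f]+[S]\big\}(s)\,ds .
\]
By Lemma \ref{tail} and \eqref{th1}, for $0\le\la\le\la_1$,
\begin{equation}\label{bulk}
\tn f_\la\le C\Big\{\|f_0\|_Y+\tn{w_{-1}S}_\la+\sup_{t\le T}e^{\la t}\|\chi_Nf(t)\|_2\Big\}.
\end{equation}
If $K_H$ is replaced by $K_H\chi_N^c$ in \eqref{le}, the last term is absent, and the same estimate gives a solution by the contraction principle.

Equation \eqref{le} also gives $\|\chi_Nf(t)\|_2\le C\|f_0\|_Y+C\int_0^t(\|f\|_Y+\|w_{-1}S\|_Y)ds$. With \eqref{bulk} and Gronwall's lemma, we obtain
\begin{equation}\label{fin}
\tn f_0\le C_T\big\{\|f_0\|_Y+\tn{w_{-1}S}_0\big\}.
\end{equation}
In particular, solutions with $\tn f_0<\infty$ are unique.

The function $G-\mu$ solves \eqref{le} with $H=(G+\mu)/2$ and $S=0$. It decays exponentially in $L^2$ by Proposition \ref{Gex}. So \eqref{bulk} proves the first assertion, with some $0<\la_2\le\min(\la_1,\la_0/2)$.

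\emph{Step 2.} We prove \eqref{Yest} for $H=\mu$, by a splitting of the kind used in \cite{Caf,AEP,GMM,GL}. Let
\[
\TT f_1+\nu f_1=K_\mu\chi_N^cf_1+S,\quad f_1(0)=f_0,\qquad f_2(t)=\int_0^tU(t-s)K_\mu\chi_Nf_1(s)\,ds.
\]
Step 1 gives $\tn{f_1}_\la\le C(\|f_0\|_Y+\tn{w_{-1}S}_\la)$. Also $\|K_\mu\chi_Nf_1\|_\cH\le C\|f_1\|_Y$. Since $K_\mu$ is bounded from $\cH$ to $Y$, Duhamel's formula shows that $\tn{f_2}_0<\infty$. Thus $f=f_1+f_2$ by uniqueness. Lemma \ref{L2} bounds $e^{\la t}\|(I-P)f_2\|_\cH$ by $C\tn{f_1}_\la$, and $Pf_2=Pf-Pf_1$. This controls the last term of \eqref{bulk} and proves \eqref{Yest}.

\emph{Step 3.} Let $H=G$ and $g=G-\mu$. Then $f$ solves \eqref{le} with $H=\mu$ and source $S+Q(g,f)+Q(f,g)$. As in Step 1, Lemma \ref{bilin} gives
\[
\|w_{-1}\{Q(g,f)+Q(f,g)\}\|_Y\le C|w_lg|_\infty\|f\|_Y .
\]
For a fixed large $T_0$, this term is absorbed when Step 2 is applied on $[T_0,T]$. On $[0,T_0]$ we use \eqref{fin}.
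\end{proof}

We now move the supremum inside the norm. For $f$ on $[0,T]\times\Om\times\R^3$ and $\la\ge0$, define
\begin{equation}\label{sharp}
f^\sharp(x,\om)=\esssup_{0<t<T,\ r>0}e^{\la t}\jb r^l|f(t,x,r\om)| .
\end{equation}
Then $|f|\le e^{-\la t}w_{-l}f^\sharp$ almost everywhere. Such inequalities may be used inside Duhamel integrals, because $Z_s$ preserves null sets.

\begin{lemma}\label{maj}
For every sufficiently large $q<\infty$ the following holds. Let $0\le\la\le\la_1$, let $f^\sharp,\Sigma\in L^{\infty-}$, and suppose that
\[
\TT|f|+|f|RG\le K_G^+|f|+e^{-\la t}w_{1-l}\Sigma .
\]
Then for every $\eta>0$
\[
\|f^\sharp\|_q\le\eta\|f^\sharp\|_{2q}+C_\eta\big\{\|w_lf_0\|_\infty+\|\Sigma\|_q+\|e^{\la t}w_3f\|_{L^2_{t,x,v}}\big\}.
\]
\end{lemma}
\begin{proof}
For $\phi\ge0$ on $D$ define
\[
\cB\phi(x,\om)=\esssup_{t,r}\jb r^l\int_0^te^{\la(t-s)-\int_s^tRG}\big\{K^+_{G(s)}(\chi_N^cw_{-l}\phi)\big\}(Z_{s-t}(x,r\om))\,ds .
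\]
By \eqref{t1} and \eqref{th1}, $\cB1\le\theta_1$. By Lemma \ref{bilin} and \eqref{max}, $\cB\phi\le C\cM[(\Pi\phi^6)^{1/6}]$, so $\|\cB\phi\|_6\le C_3\|\phi\|_6$. H\"older's inequality gives $\cB\phi\le\theta_1^{1-6/q}(\cB\phi^{q/6})^{6/q}$. Therefore
\[
\|\cB\phi\|_q\le\theta_1^{1-6/q}C_3^{6/q}\|\phi\|_q,
\]
and the constant is less than one for large $q$.

Put $\beta(x)=\esssup_te^{\la t}|\chi_Nf(t,x)|_2$. Duhamel's formula, \eqref{t2} and \eqref{max} give $f^\sharp\le\|w_lf_0\|_\infty+\cB f^\sharp+C\cM\beta+C\cM\Sigma$. Hence
\begin{equation}\label{m1}
\|f^\sharp\|_q\le C\{\|w_lf_0\|_\infty+\|\Sigma\|_q+\|\beta\|_q\}.
\end{equation}
Since $\|\beta\|_{2q}\le C\|f^\sharp\|_{2q}$, interpolation gives
\begin{equation}\label{m2}
\|\beta\|_q\le\eta\|f^\sharp\|_{2q}+C_\eta\|\beta\|_2 .
\end{equation}

It remains to estimate $\|\beta\|_2$. Let $a(t,x)=e^{\la t}|w_3f(t,x)|_2$, so that $a\le C\bar a$ with $\bar a=(\Pi(f^\sharp)^2)^{1/2}$. Let $c=\nu_0/2$ and $\de>0$. For $r\le N$, the second bound in \eqref{t2} gives
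\[
e^{\la t}|f(t,x,r\om)|\le\|w_lf_0\|_\infty+C\cM\Sigma+C\de\cM\bar a+C\mathcal I,
\]
\[
\mathcal I=\mathbf 1_{t>\de}\int_\de^te^{-cs}a(t-s,X(-rs;x,\om))\,ds.
\]
We apply the Cauchy--Schwarz inequality and substitute $(\tau,\si)=(t-s,rs)$. The Jacobian is $s\ge\de$, and $s\ge\si/N$. Thus
\[
\int_0^N\mathcal I^2\,dr\le\frac C\de\int_0^\infty e^{-c\si/N}\int_0^Ta(\tau,X(-\si;x,\om))^2\,d\tau\,d\si .
\]
The right side does not depend on $t$, and its integral over $D$ is at most $C\de^{-1}\|a\|^2_{L^2_{t,x}}$. Consequently
\[
\|\beta\|_2\le C\big\{\|w_lf_0\|_\infty+\|\Sigma\|_2+\de\|f^\sharp\|_2+\de^{-1/2}\|a\|_{L^2_{t,x}}\big\}.
\]
Combine this with \eqref{m1} and \eqref{m2}, and take $\de$ small in terms of $\eta$.
\end{proof}

\section{Nonlinear estimates for the weakly inhomogeneous data}\label{non}
Write $F=G+f$ and $\Gamma=\Qg(F,F)-\Qg(G,G)=\Qg(2G+f,f)$. For $n\in\mathbb N\cup\{\infty\}$ consider
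\begin{equation}\label{En}
\TT f+fRG=\chi_n\{\min(\Gamma,n)-FRf\},\qquad f(0)=f_0=F_0-G_0.
\end{equation}
For $n=\infty$ this is \eqref{be}, because $G$ is radial.

Let $n<\infty$, $F_0\ge0$ and $\|w_lf_0\|_\infty<\infty$. If $F$ is replaced by $|F|$ in $\Qg(F,F)$, the right side of \eqref{En} is locally Lipschitz in the norm $\|w_l\cdot\|_\infty$. So there is a unique local solution. It satisfies
\[
\begin{aligned}
\TT F+FRF&=\min\{\Qg(|F|,|F|),\,\Qg(G,G)+n\}&&\text{for }|v|\le n,\\
\TT F+FRG&=\Qg(G,G)&&\text{for }|v|>n.
\end{aligned}
\]
Hence $F\ge0$, and the absolute values can be dropped. Moreover $F\le\|F_0\|_\infty+(C+n)t$ for $|v|\le n$, and $w_l|f|\le\|w_lf_0\|_\infty$ for $|v|>n$. The solution, which we denote by $f_n$, is therefore global. By Gronwall's lemma it depends continuously on $f_0$ in the norm $\|w_l\cdot\|_\infty$, uniformly on bounded time intervals.

The aim of this section is a bound that does not depend on $n$.

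\begin{proposition}\label{apr}
There are $\vps_0,\la>0$ and $T_n\to\infty$ with the following property. For $F_0$ as in Theorem \ref{mth} and large $n$, the function \eqref{sharp} formed on $[0,T_n]$ satisfies $\|f_n^\sharp\|_p\le C_p\vps$ for all $p<\infty$. Under \eqref{nc}, this also holds for $p=\infty$.
\end{proposition}

Besides $f^\sharp$, we use the smaller quantities
\[
f^\flat(x,\om)=\esssup_{0<t<T,\ r>0}e^{\la t}\frac{|f(t,x,r\om)|}{m(r)}\le f^\sharp(x,\om),\qquad u(x)=\big(\Pi(f^\flat)^6\big)^{1/6}.
\]
The singular weight discounts slow particles, which do not travel far enough to average. We have $\|u\|_p\le\|f^\sharp\|_p$ for $p\ge6$. By Lemma \ref{bilin},
\begin{equation}\label{nl}
\begin{gathered}
|\Gamma|+G|Rf|\le Ce^{-\la t}w_{1-l}(1+u)u,\\
|\Qg(f,f)|+|fRf|\le Ce^{-2\la t}w_{1-l}(u+f^\sharp)u.
\end{gathered}
\end{equation}

As in work on large-amplitude solutions \cite{DW,DKL}, we keep the nonlinear loss term as a damping. The next lemma bounds it from below at almost every point, although $f$ is small only in an integral norm.

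\begin{lemma}\label{vac}
There are $\nu_1\in(0,\nu_0]$, $\de_1>0$ and $N_0$, independent of $T$ and of $\la\ge0$, with the following property. If $f$ is an admissible solution of \eqref{En} with $N_0\le n\le\infty$, $F\ge0$ and $\|w_lf_0\|_\infty+\|f^\sharp\|_8\le\de_1$, then $RF\ge\nu_1\jb v$ almost everywhere on $[0,T]$.
\end{lemma}
\begin{proof}
By Lemma \ref{geo}(b) and symmetry, there is $\si_0>0$ such that for every $x\in\Om$ the set $\mathcal C_x=\{\om:[x,x-\si_0\om]\subset\Om\}$ covers at least a quarter of the sphere. Put $\tau_0=\si_0/N_0$.

Where $f<0$ we have $0\le F\le G$. So by \eqref{En} and \eqref{nl}, the negative part $f_-$ satisfies
\[
0\le f_-\le G,\qquad\TT f_-+\nu_0f_-\le C(u+u^2).
\]
Let $|v|\le N_0$ and $\hat v\in\mathcal C_x$. Integrating back over the time $\min(t,\tau_0)$, we get
\[
f_-(t,x,v)\le\de_1+\mathbf 1_{t>\tau_0}e^{-\nu_0\tau_0}G(t-\tau_0,v)+C\int_0^{\tau_0}(u+u^2)(x-sv)\,ds.
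\]
The integral of the last term over these $v$ is at most $C_{N_0}I(u+u^2)(x)\le C_{N_0}\|u+u^2\|_4\le C_{N_0}\de_1$, provided $\de_1\le1$. Since $G$ is radial with mass one,
\[
\int_{\R^3}(G-f_-)\,dv\ge\frac14\Big(1-CN_0^{3-l}-e^{-\nu_0\si_0/N_0}\Big)-C_{N_0}\de_1,
\]
once $N_0$ is so large that the bracket is positive. This is possible because $l>4$. Now choose $\de_1$ so that the right side is positive, and apply \eqref{lb} to $G-f_-=\min(F,G)$.
\end{proof}

The next lemma is where the inequality $9/4>2$ is used. From now on $c_0=\nu_1/2$ in the definition of $\cE$.

\begin{lemma}\label{rev}
Let $0\le\la\le\nu_1/2$ and $q\ge48$, and let $B\ge0$ satisfy $\|B\|_{L^p(D)}\le b_p<\infty$ for all $p<\infty$. Suppose that $f^\sharp\in L^{\infty-}$ and
\begin{equation}\label{sub}
\TT|f|+\nu_1\jb v|f|\le C_4e^{-\la t}w_{1-l}(B+u)u,\qquad\de:=\|w_lf_0\|_\infty+\|f^\sharp\|_q\le1 .
\end{equation}
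Then $\|f^\sharp\|_p\le C_p\de$ for all $p<\infty$. The constants depend on $B$ only through the sequence $(b_p)$.
\end{lemma}
\begin{proof}
Put $\vps=\|w_lf_0\|_\infty$. By Duhamel's formula,
\[
e^{\la t}\jb r^l|f(t,x,r\om)|\le\vps+C_4\int_0^\infty e^{-c_0\jb rs}\jb r\,[(B+u)u](\Phi_{-rs}(x,\om))\,ds .
\]
We use this in two ways: with \eqref{max}, and after multiplying by $r/\jb r$ and substituting $\si=rs$. The results are
\begin{equation}\label{two}
f^\sharp\le\vps+C\cM[(B+u)u],\qquad f^\flat\le\vps+C\cE[(B+u)u].
\end{equation}
Set
\[
\psi=(\cE u^6)^{1/6},\qquad h=\vps+\big\{(\cE B^6)^{1/6}+\psi\big\}\psi.
\]
By H\"older's inequality, $f^\flat\le Ch$. For $g\ge0$ we have $\cE g\le e^{c_0|\si|}(\cE g)\circ\Phi_\si$, and hence $h^6\le C\cA h^6$. It follows that
\[
\psi^6=\cE\Pi(f^\flat)^6\le C\cE\Pi\cA h^6\le C\sum_{j\in\mathbb Z}e^{-c_0|j|}(\cA\Pi\cA h^6)\circ\Phi_j .
\]
For $p\ge48$, Proposition \ref{gain} with exponent $p/12$ now gives
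\[
\|\psi\|_{9p/8}\le C_p\|h\|_{p/2}\le C_p\big\{\vps+(b_p+\|\psi\|_p)\|\psi\|_p\big\}.
\]
We start from $\|\psi\|_q\le C\|u\|_q\le C\de$ and iterate. This gives $\|\psi\|_p\le C_p\de$ for all $p<\infty$. The same bound follows for $h$, then for $f^\flat$ and $u$, and finally for $f^\sharp$ by \eqref{two}.
\end{proof}

\begin{proof}[The proof of Proposition \ref{apr}]
Fix $l'\in(6,l)$ with $l'\ge l-1$. All preceding results also hold with $l'$ in place of $l$. We choose $\la_2\le\la_1$, $\nu_1$, $\de_1$, $N_0$ and $q\ge48$ so that they serve for both exponents, and set $\la=\frac12\min(\la_2,\nu_1)$. Let $T_n\to\infty$ so slowly that
\[
\gamma_n:=(1+T_n)e^{2\la T_n}n^{l'-l}\to0 .
\]

\emph{Step 1.} Write $f=f_n$ and $\de=\vps+\|f^\sharp\|_q$. We claim that there are $\de_0,C_*>0$ such that, for large $n$,
\begin{equation}\label{boot}
\de\le\de_0\quad\Longrightarrow\quad\de\le C_*\vps\ \text{ and }\ \|f^\sharp\|_p\le C_p\de\ \text{ for all }p<\infty.
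\end{equation}
Equation \eqref{En} can be written as
\[
\TT f+(\chi_nRF+\chi_n^cRG)f=\chi_n\{\min(\Gamma,n)-GRf\}.
\]
For small $\de_0$, Lemma \ref{vac} and \eqref{nl} give \eqref{sub} with $B=1$. So $\|f^\sharp\|_p\le C_p\de$ by Lemma \ref{rev}. In particular $\Sigma=C(u+f^\sharp)u$ satisfies $\|\Sigma\|_q\le C\de^2$. Since $|\min(\Gamma,n)|\le|\Gamma|$, \eqref{En} and \eqref{nl} show that Lemma \ref{maj} applies with this $\Sigma$.

To estimate the $L^2$ norm in that lemma, we write
\begin{equation}\label{err}
\TT f+fRG=K_Gf+Q(f,f)-e_n,\qquad e_n=\chi_n^c(\Gamma-FRf)+\chi_n(\Gamma-n)_+ .
\end{equation}
As $(\Gamma-n)_+\le\Gamma^2/n$ and $l'\ge l-1$,
\begin{equation}\label{en}
|e_n|\le Cn^{l'-l}w_{1-l'}(1+u+f^\sharp)^3u .
\end{equation}
We have $Pf_0=0$ and $PQ(f,f)=0$, so \eqref{Pf} gives $\|Pf(t)\|_\cH\le CT_nn^{l'-l}\de$. Proposition \ref{Ydec}, with exponent $l'$ and rate $2\la$, yields
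\[
\|w_3f(t)\|_2\le Ce^{-2\la t}(\vps+\de^2+\gamma_n\de),\qquad t\le T_n.
\]
Lemma \ref{maj}, with exponent $l$, now gives
\[
\de\le C\eta\de+C_\eta(\vps+\de^2+\gamma_n\de).
\]
Choose $\eta$ small, then $\de_0$ small and $n$ large. This proves \eqref{boot}.

\emph{Step 2.} The data $G_0+\tau f_0$, $0\le\tau\le1$, are nonnegative and satisfy \eqref{con}. For fixed $n$, the corresponding $\de$ is continuous in $\tau$ and vanishes at $\tau=0$. If $C_*\vps_0<\de_0$, then by \eqref{boot} it never reaches $\de_0$. This proves the assertion for $p<\infty$.

\emph{Step 3.} Assume \eqref{nc}, and suppose that $\|u\|_\infty\le1$. By \eqref{two} with $B=1$ and H\"older's inequality, $u^6\le C\vps^6+C\cG u^6$. We iterate this once and apply Proposition \ref{unif}:
\[
\|u\|_\infty^6\le C\vps^6+C\|\cG^2u^6\|_\infty\le C\vps^6+\tfrac12\|u\|_\infty^6+C\|u\|_6^6 .
\]
By Step 2, $\|u\|_\infty\le C\vps$. The norm $\|u\|_\infty$ is also continuous in $\tau$. So, for small $\vps_0$, the argument of Step 2 removes the assumption $\|u\|_\infty\le1$. The first bound in \eqref{two} then gives $\|f^\sharp\|_\infty\le C\vps$.
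\end{proof}

\section{The proof of Theorem \ref{mth}}\label{proof}
We keep $l'$, $\la$ and $q$ from the proof of Proposition \ref{apr}.

\begin{proof}[The proof of Theorem \ref{mth}]
\emph{Existence and decay.} By Proposition \ref{apr}, along a subsequence $f_n^\sharp\rightharpoonup\Psi$ in $L^2(D)$, and $f_n\rightharpoonup f$ in $L^2((0,T)\times\Om\times\R^3)$ for every $T$. We have $\|\Psi\|_p\le C_p\vps$ for $p<\infty$. Under \eqref{nc}, and so in domains of finite type by Lemma \ref{ftlem}, the same holds for $p=\infty$. The inequalities $\pm w_lf_n\le e^{-\la t}f_n^\sharp$ and $G+f_n\ge0$ pass to weak limits. Together with Proposition \ref{Ydec}, this shows that $F=G+f$ is nonnegative and satisfies \eqref{main}.

We now pass to the limit in \eqref{err}. By \eqref{nl} and \eqref{en}, $\TT f_n$ and $Q(f_n,f_n)$ are bounded in $L^2((0,T)\times\Om\times\R^3)$, and $e_n\to0$ there. Also $w_3f_n$ is bounded in $L^4_{t,x}L^2_v$. The averaging lemma and a density argument then give
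\[
\int w_3f_n\varphi\,dv\to\int w_3f\varphi\,dv\quad\text{in }L^2((0,T)\times\Om),\qquad\text{for every }\varphi\in L^2(\R^3).
\]
For $\varphi\in C_c(\R^3)$, the weak form of the collision operator is
\[
\int Q(f_n,f_n)\varphi\,dv=\iint A_\varphi(v,v_*)\,(w_3f_n)(v)\,(w_3f_n)(v_*)\,dvdv_*,\qquad|A_\varphi|\le C\jb v^{-2}\jb{v_*}^{-2}.
\]
Approximating $A_\varphi$ in $L^2(\R^6)$ by finite sums of tensor products, we see that this converges in $L^1_{t,x}$ to $\int Q(f,f)\varphi\,dv$. Hence $Q(f_n,f_n)\rightharpoonup Q(f,f)$. The relation \eqref{mild} is preserved by weak $L^2$ limits, after a modification on a null set. So $F$ solves \eqref{be}.

\emph{Uniqueness.} Let $\widetilde F=G+\tilde f\ge0$ be another admissible solution and put $g=\widetilde F-F$. Suppose that $g\not\equiv0$, and let $T_0\ge0$ be the largest time up to which $g$ vanishes. We work on $[0,T_0+\tau]$, $0<\tau\le1$, and form $g^\sharp$, $g^\flat$ and the corresponding $u$ with the exponent $l'$.

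By admissibility and Lemma \ref{bilin}, there is $\Psi_1\in L^{\infty-}$ with $w_l|g|+w_{l-1}|\TT g|\le\Psi_1$ on $[0,T_0+1]$. Thus $w_l|g|\le\min(1,\tau\jb v)(\Psi_1+\cM\Psi_1)$, and so
\[
g^\sharp\le e^{\la(T_0+1)}\tau^{l-l'}(\Psi_1+\cM\Psi_1).
\]
In particular $\|g^\sharp\|_{2q}\to0$ as $\tau\to0$. For small $\vps_0$ and $\tau$, Lemma \ref{vac} applies to $\tilde f=f+g$ and gives $R\widetilde F\ge\nu_1\jb v$. Since
\[
\TT g+gR\widetilde F=\Qg(2F+g,g)-FRg,\qquad g(0)=0,
\]
Lemma \ref{rev} applies to $g$, with exponent $l'$ and $B=1+\Psi+(\Pi\Psi^6)^{1/6}$. It gives $\|g^\sharp\|_{2q}\le C\|g^\sharp\|_q$, with $C$ independent of $\widetilde F$, $T_0$ and $\tau$.

On the other hand, $g$ solves \eqref{le} with $H=G$ and $S=Q(\tilde f,\tilde f)-Q(f,f)$, and $Pg=0$. By Lemma \ref{bilin},
\[
|S|\le e^{-2\la t}w_{1-l'}\Sigma,\qquad\|\Sigma\|_q\le C(\vps+\|g^\sharp\|_{2q})\|g^\sharp\|_{2q},
\]
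for some $\Sigma\in L^{\infty-}$. Proposition \ref{Ydec} with rate $2\la$ gives $\|w_3g(t)\|_2\le Ce^{-2\la t}\|\Sigma\|_q$. Lemma \ref{maj} then gives
\[
\|g^\sharp\|_q\le\big\{C\eta+C_\eta(\vps+\|g^\sharp\|_{2q})\big\}\|g^\sharp\|_q .
\]
Choose $\eta$ and then $\vps_0$ small, both independently of $\widetilde F$. For small $\tau$ the factor in braces is less than one. Hence $g=0$ on $[0,T_0+\tau]$, contrary to the definition of $T_0$.
\end{proof}

\end{document}
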